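# A rational form of the residue isomorphism for Drinfeld cusp forms, and the algebraic relations among its periods

Claude

*Autonomous unpublished manuscript*

**Abstract.** Residues identify Drinfeld cusp forms with harmonic cochains. Both spaces are defined over the global field $F$, but the identification requires scalars in $\mathbb C_\infty$. We show that the discrepancy is a single Euler product of Hecke operators: dividing by it gives a Hecke-equivariant isomorphism over $F$. We then determine all algebraic relations among the entries of the residue map. Its Zariski closure over $F$ is a torsor under the algebraic group generated by almost all $T_{\mathfrak p}$. The results hold for every coefficient ring, level, weight, type and rank.

## Introduction

A space of classical cusp forms has one rational structure coming from $q$-expansions and another coming from modular symbols. By theorems of Manin and Shimura, the two differ on each eigenform by periods, which are essentially critical $L$-values. The algebraic relations among these periods are predicted by Grothendieck's period conjecture, which is open.

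Let now $F$ be a global function field with a distinguished place $\infty$. Building on Teitelbaum [Te] and Böckle [Bö1], Böckle, Gräf and Perkins [BGP] proved that in rank two, for every adelic level $\mathcal K$, there are Hecke-equivariant isomorphisms
$$\operatorname{Res}\colon S_{k,l}(\mathcal K)\xrightarrow{\ \simeq\ }C_{k,l}(\mathcal K)\otimes_F\mathbb C_\infty,\qquad C_{k,l}(\mathcal K)\xrightarrow{\ \simeq\ }\mathrm{St}_{\mathcal K}\otimes_{\mathrm{GL}_2(F)}V_{k,l}.$$
Here $S_{k,l}(\mathcal K)$ is the space of cusp forms and $C_{k,l}(\mathcal K)$ is the $F$-vector space of invariant harmonic cochains with values in $V_{k,l}$. They also showed that the cochain space is exact in its coefficient module, which produces Hecke-stable filtrations.

The map $\operatorname{Res}$ is analytic, and their theorem does not locate the image of the space $S_{k,l}(\mathcal K,F)$ of forms defined over $F$. We determine this image in every rank $r\ge2$. For an integer $n\ge0$ with $n>l-k/r$, even in the sense defined below, and a finite set $S$ of primes containing those of the level, put
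$$\mathcal L=\zeta(n)^{-1}\prod_{\mathfrak p\notin S}\bigl(1-\mathfrak p^{[-n]}T_{\mathfrak p}\bigr)^{-1}.$$
If $l<k/r$, one may simply take $\mathcal L=\prod(1-T_{\mathfrak p})^{-1}$. Let $H\subset \mathrm{GL}(C_{k,l}(\mathcal K))$ be the smallest algebraic subgroup containing almost all $T_{\mathfrak p}$.

**Theorem** (Theorem 5.1, Corollary 5.2). *Let $k\ge r\ge 2$ and $l\in\mathbb Z$, and let $\mathcal K\subset\mathrm{GL}_r(\mathbb A)$ be compact open.*

*(a) The map $\mathcal L^{-1}\circ\operatorname{Res}$ restricts to an isomorphism of $F$-vector spaces*
$$S_{k,l}(\mathcal K,F)\xrightarrow{\ \simeq\ }C_{k,l}(\mathcal K),$$
*equivariant for the full Hecke algebra of $\mathcal K$.*

*(b) The Zariski closure of $\operatorname{Res}$ over $F$, in the variety of isomorphisms between these two spaces, is $H\circ\operatorname{Res}$. In particular, the entries of $\operatorname{Res}$ generate a field of transcendence degree $\dim H$ over $F$.*

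*(c) An $F$-subspace of $C_{k,l}(\mathcal K)$ is stable under almost all $T_{\mathfrak p}$ if and only if the corresponding space of cusp forms is defined over $F$.*

For $r=2$, part (a) brings the isomorphisms and filtrations of [BGP] down to $F$. At a fixed level, an abstract isomorphism could be had from the Noether–Deuring theorem. The content of (a) is that $\operatorname{Res}$ itself is rational up to an explicit central Hecke operator, and this also gives an isomorphism for all levels at once (Corollary 5.3). Part (b) is the analog of the period conjecture, with $H$ as motivic Galois group. We do not assume that the $T_{\mathfrak p}$ are semisimple. We do not treat integral structures, and we compute $H$ only in an example.

Section 1 sets up the residue map over $\mathbb C_\infty$. For $r>2$ its bijectivity is expected in [BGK], following work of Gräf for $r=3$. We need it as an input and, lacking a published reference, supply the necessary arguments in the Appendix.

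In Section 2 we prove (a) for $l=0$ by showing that $\mathcal L$ turns Poincaré series into sums of products of Eisenstein series. The classical models are [KZ] and [BG]; for related Poincaré series in rank two see [Ge] and [BP]. Section 3 shows that $T_{(a)}$ is, up to a twist, a polynomial function of $a$. For eigenvalues in rank two, the closest earlier result is Böckle's theorem [Bö2] that they come from algebraic Hecke characters.

In Section 4 we deform $\mathcal L$ in an auxiliary variable, an idea due to Pellarin [Pe] (see also [ANT]). We then apply the criterion of [ABP] in Chang's form [Ch]. The model for (b) is Papanikolas' theorem on $t$-motives [Pa], and related results on CM periods are in [BCPW]. Section 5 completes the proof and gives examples.

### Notation and conventions

- $\mathbb F_q$ is the constant field of $F$, $p$ its characteristic, and $A\subset F$ the ring of functions with no pole outside $\infty$. We write $\hat A$ for its profinite completion and $\mathbb A=\hat A\otimes_AF$. The ideal of $x\in\mathbb A^\times$ is $(x)$.
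- We put $|\mathfrak a|=\#A/\mathfrak a$ and normalize the absolute value of $\mathbb C_\infty$ by $|a|=|(a)|$ for $0\neq a\in A$. A uniformizer of $F_\infty$ is $\pi$. We fix a nonconstant $\theta\in A$.
- $G=\mathrm{GL}_r$. For a proper nonzero ideal $\mathfrak n$, the principal congruence subgroup of $G(\hat A)$ is $\mathcal K(\mathfrak n)$. The group of fractional ideals prime to $\mathfrak n$, modulo those with a generator $\equiv1\bmod\mathfrak n$, is $\mathrm{Cl}_{\mathfrak n}$.
- Let $h_A$ be the class number of $A$. An integer $n$ is *even* if $(q-1)h_A$ divides $n$. Then $\mathfrak a^{[n]}:=\alpha^{n/h_A}$, where $\mathfrak a^{h_A}=(\alpha)$, is well defined and multiplicative. We put $\zeta(n)=\sum_{\mathfrak a}\mathfrak a^{[-n]}$ for even $n>0$, and $\zeta(0):=1$.

## 1. Cusp forms and harmonic cochains

### 1.1. The residue isomorphism

Row vectors in $F_\infty^r$ are regarded as linear forms in a column vector $z$. Let $\tilde\Omega\subset\mathbb C_\infty^r$ be the set on which no nonzero such form vanishes. For $\ell\in G(F_\infty)$ with rows $\ell_i$, and $\mathbf m\in\mathbb Z^r$, write $\ell^{\mathbf m}=\prod(\ell_iz)^{m_i}$. Put $\mathbf 1=(1,\dots,1)$.

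The space $S_{k,l}(\mathcal K)$ consists of the functions $f$ on $\tilde\Omega\times G(\mathbb A)/\mathcal K$ that are holomorphic and homogeneous of degree $-k$ in $z$, satisfy
$$f(\gamma z,\gamma g)=\det(\gamma)^{-l}f(z,g)\qquad(\gamma\in G(F)),$$
and for which every $f(\cdot,g)$ vanishes at infinity in the sense of [BBP, §§5–6]. Thus $f(\cdot,g)$ is a cusp form for $\Gamma_g=G(F)\cap g\mathcal Kg^{-1}$.

Let $X$ be the Bruhat–Tits building of homothety classes of norms on $F_\infty^r$. A point $z\in\tilde\Omega$ defines the norm $v\mapsto|vz|$. We put $\operatorname{vol}(z)=|\det\ell|^{-1}\prod|\ell_iz|$ for any basis $\ell$ orthogonal for this norm. Then $\operatorname{vol}(\gamma z)=|\det\gamma|\operatorname{vol}(z)$.

For an abelian group $N$, the group $C_{\rm har}(N)$ of harmonic cochains consists of the alternating $N$-valued functions on oriented chambers that have boundary zero. The norms for which $\ell$ is orthogonal form an apartment, identified with $\mathbb R^r/\mathbb R$ by the logarithms of the norms of the $\ell_i$. Its fundamental cycle is $[\ell]\in C_{\rm har}(\mathbb Z)$, and $\gamma[\ell]=[\ell\gamma^{-1}]$.

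Let $U\subset G$ be the upper unipotent subgroup. By the description of $H^{r-1}_c(X)$ in [BS], the formula
$$c(\sigma)=\int_{U(F_\infty)}(u[1])(\sigma)\,d\mu_c(u)\tag{1}$$
gives a bijection $c\mapsto\mu_c$ from $C_{\rm har}(N)$ to the finitely additive $N$-valued functions on compact open subsets of $U(F_\infty)$. Here $U(F_\infty)$ acts by left translation and diagonal matrices act by conjugation.

Let $V_{k,l}$ be the dual of $F[z]_{k-r}$, on which $(\gamma P)(z)=\det(\gamma)^{l-1}P(\gamma^{-1}z)$. Let $C_{k,l}(\mathcal K)$ be the space of $G(F)$-equivariant maps $G(\mathbb A)/\mathcal K\to C_{\rm har}(V_{k,l})$, written $g\mapsto c_g$. The following is proved in the Appendix; for $r=2$ it goes back to [Te].

**Proposition 1.1.**

*(a) There is a unique continuous linear map $\operatorname{res}$ from holomorphic functions of degree $-r$ on $\tilde\Omega$ to $C_{\rm har}(\mathbb C_\infty)$ such that $\operatorname{res}(\ell^{-\mathbf 1})=\det(\ell)^{-1}[\ell]$, and $\operatorname{res}(\ell^{-\mathbf m})=0$ for all other $\mathbf m$ with sum $r$.*

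*(b) Let $\mathcal K=\mathcal K(\mathfrak n)$ and $\Gamma=\Gamma_g$. All elements of $C_{\rm har}(V_{k,l}\otimes\mathbb C_\infty)^\Gamma$ are supported on one finite set of $\Gamma$-orbits. The space $C_{\rm har}(V_{k,l})^\Gamma$ is spanned by the sums $\sum_{\gamma\in\Gamma}\gamma([\ell]\otimes v)$ with $\ell\in G(F)$ and $v\in V_{k,l}$.*

*(c) If $f$ is a cusp form of weight $k$ for such a $\Gamma$, then $|f|\operatorname{vol}^{k/r}$ is bounded. If $f\neq0$, then $\operatorname{res}(Pf)\ne0$ for some $P\in F[z]_{k-r}$.*

By (b), $C_{k,l}(\mathcal K)$ is finite-dimensional and each $c_g$ takes its values in a finitely generated $A$-module. By (a) and (b), the rule $(\operatorname{Res}f)_g(\sigma)(P)=\operatorname{res}(Pf(\cdot,g))(\sigma)$ defines a Hecke-equivariant map $\operatorname{Res}\colon S_{k,l}(\mathcal K)\to C_{k,l}(\mathcal K)\otimes\mathbb C_\infty$.

For $\Phi\colon G(\mathbb A)/\mathcal K\to F$ of finite support, and $\mathbf m\in\mathbb Z_{\ge1}^r$ with sum $k$, define the Poincaré series
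$$\Theta_{\mathbf m}(\Phi)(z,g)=\sum_{\gamma\in G(F)}\Phi(\gamma g)\det(\gamma)^l\,\gamma^{-\mathbf m}.$$

**Proposition 1.2.** *The map $\operatorname{Res}$ is bijective. For $\mathcal K=\mathcal K(\mathfrak n)$, the $F$-span of the $\operatorname{Res}\Theta_{\mathbf m}(\Phi)$ is $C_{k,l}(\mathcal K)$.*

*Proof.* For fixed $g$, the rows of the matrices $\gamma$ in the sum are nonzero vectors of a fixed lattice, and $|\det\gamma|$ takes finitely many values. So the series converges locally uniformly. Some row of $\gamma$ involves $z_1$, so the series vanishes at infinity. It therefore lies in $S_{k,l}(\mathcal K)$.

Let $(v_{\mathbf m})$ be the basis of $V_{k,l}$ dual to the monomials $z^{\mathbf m-\mathbf 1}$. Proposition 1.1(a) gives
$$(\operatorname{Res}\Theta_{\mathbf m}(\Phi))_g=\sum_\gamma\Phi(\gamma g)\,\gamma^{-1}([1]\otimes v_{\mathbf m}).$$
This sum is finite on each chamber: if the rows of $\gamma$ are orthogonal for a fixed norm, the product of their lengths is a constant times $|\det\gamma|$. Hence it has values in $V_{k,l}$. For $\Phi$ the characteristic function of $\ell g\mathcal K$ it equals $\sum_{\gamma\in\Gamma_g}\gamma([\ell]\otimes\ell^{-1}v_{\mathbf m})$, and the series vanishes outside $G(F)g\mathcal K$. Both claims for $\mathcal K(\mathfrak n)$ now follow from Proposition 1.1(b),(c). For general $\mathcal K$, take invariants in the union over $\mathfrak n$. ∎

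### 1.2. Hecke operators

Let $S$ be a finite set of primes with $\mathcal K=\mathcal K_S\times G(\hat A^S)$. For $\mathfrak a$ prime to $S$ we define, on forms and on cochains,
$$(T_{\mathfrak a}f)(\cdot,g)=\sum_yf(\cdot,gy^{-1}),\qquad y\in G(\hat A^S)\backslash\{y\in M_r(\hat A^S):(\det y)=\mathfrak a\}.$$
These operators are central in the Hecke algebra of $\mathcal K$. In Tamagawa's formula [Sh, Theorem 3.21], the series $\sum_jT_{\mathfrak p^j}Z^j$ is the inverse of a polynomial congruent to $1-T_{\mathfrak p}Z$ modulo $|\mathfrak p|$. So in characteristic $p$ the map $\mathfrak a\mapsto T_{\mathfrak a}$ is completely multiplicative.

The function $|f(z,g)|\operatorname{vol}(z)^{k/r}|(\det g)|^{l-k/r}$ is $G(F)$-invariant, and it is bounded by Proposition 1.1(c). Taking its supremum as a norm, we get
$$\|T_{\mathfrak a}\|\le|\mathfrak a|^{l-k/r}.\tag{2}$$

### 1.3. Rational forms

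Here we allow $r=1$, and we use [Dr] and [BBP, §§8–12]. Let $\mathcal M_{\mathfrak n}$ be the moduli scheme over $F$ of Drinfeld modules of rank $r$ and level $\mathfrak n$. The point $(z,g)$ corresponds to the lattice $(F^r\cap\hat A^rg^{-1})z$. A modular form of weight $k$ and type $0$ is a section, over some $\mathcal M_{\mathfrak n}\otimes\mathbb C_\infty$, of the $k$-th power of the dual of the Lie algebra. It is *rational* if it is defined over $F$.

Rational forms make up a $G(\mathbb A)$-stable graded $F$-algebra, and $F$-independent rational forms are $\mathbb C_\infty$-independent. For $n\geq1$ and $\phi\colon\mathbb A^r\to F$ locally constant with compact support, the Eisenstein series
$$E_{n,\phi}(z,g)=\sum_{0\ne v\in F^r}\phi(vg)(vz)^{-n}$$
is rational. Indeed, after scaling we may take for $\phi$ the characteristic function of a coset of $\hat A^r$. Goss polynomials [Ge, §3] then express $E_{n,\phi}$ through the inverse of a torsion point and the coefficients of the exponential of the universal Drinfeld module.

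For $r=1$ we set $z=1$. A form of weight $n\in\mathbb Z$ is then a function $w$ on some $\mathbb A^\times/\mathcal K(\mathfrak n)$ with $w(\alpha x)=\alpha^nw(x)$ for $\alpha\in F^\times$. By [Dr, §8], $\mathcal M_{\mathfrak n}$ is the spectrum of a separable field extension of $F$, with $\mathcal M_{\mathfrak n}(\mathbb C_\infty)=\mathrm{Cl}_{\mathfrak n}$. So a nonzero rational form of rank one has a rational inverse.

Let $n>0$ be even, and let $\phi$ be the characteristic function of $\hat A$. Summing $-(y)^{[-n]}E_{n,\phi}(xy)$ over representatives $y$ of the ideal classes shows that
$$w_n(x)=\zeta(n)\,(x)^{[n]}$$
is rational. Hence
$$\zeta(n+m)\in F^\times\zeta(n)\zeta(m)\qquad(n,m\ge0\text{ even}).\tag{3}$$

**Definition 1.3.** For $l\ne0$, a form $f\in S_{k,l}(\mathcal K)$ is *rational* if the type $0$ form $w(\det g)f(z,g)$ is rational for every rational rank one form $w$ of weight $l$. The rational elements of $S_{k,l}(\mathcal K)$ form the space $S_{k,l}(\mathcal K,F)$.

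In §5.2 we compare this with rationality of $u$-expansions.

## 2. Poincaré series and products of Eisenstein series

Let $l=0$. By (2), the operator $\mathcal L=\sum_{\mathfrak a}T_{\mathfrak a}=\prod_{\mathfrak p\notin S}(1-T_{\mathfrak p})^{-1}$ converges and is invertible.

**Proposition 2.1.** *We have $\operatorname{Res}S_{k,0}(\mathcal K,F)=\mathcal L\,C_{k,0}(\mathcal K)$.*

*Proof.* The right side does not change if $S$ is enlarged. We may assume $\mathcal K=\mathcal K(\mathfrak n)$, since the general case follows by intersecting with $C_{k,0}(\mathcal K)\otimes\mathbb C_\infty$. Choose Poincaré series whose residues form a basis of $C_{k,0}(\mathcal K)$. Enlarge $S$, which is nonempty, so that each $\Phi$ involved is the product of a function $\Phi_S$ with the characteristic function of $G(\hat A^S)$.

The operator $T_{\mathfrak a}$ replaces the second factor by the characteristic function of the integral matrices with determinant ideal $\mathfrak a$. Summing over $\mathfrak a$ gives
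$$\mathcal L\,\Theta_{\mathbf m}(\Phi)(z,g)=\sum_{\gamma\in G(F)}\tilde\Phi(\gamma g)\,\gamma^{-\mathbf m},\qquad\tilde\Phi=\Phi_S\otimes 1_{M_r(\hat A^S)}.$$
Extend $\Phi_S$ by zero to singular matrices. Then $\tilde\Phi$ is locally constant with compact support on $M_r(\mathbb A)$. So it is a finite sum of products $\phi_1\otimes\dots\otimes\phi_r$ of functions of the rows.

Singular matrices contribute zero, so we may let $\gamma$ run over all matrices with nonzero rows. Therefore
$$\mathcal L\,\Theta_{\mathbf m}(\Phi)=\sum E_{m_1,\phi_1}\cdots E_{m_r,\phi_r},$$
which is rational. We have found a $\mathbb C_\infty$-basis of $S_{k,0}(\mathcal K)$ consisting of rational forms. It is then an $F$-basis of $S_{k,0}(\mathcal K,F)$. ∎

**Remark 2.2.** Let $W_n$ be the space of $F$-valued rank one forms of weight $n$ and level $\mathfrak n$. On it $\|T_{\mathfrak a}\|=|\mathfrak a|^{-n}$ for the norm $\sup|w(x)|\,|(x)|^{-n}$. For $n>0$ it is spanned by the rank one Poincaré series, which are finite sums. The same proof shows that the rational forms of weight $n>0$ and level $\mathfrak n$ are exactly the elements of $\mathcal LW_n$.

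## 3. Hecke operators as polynomial functions

A map from an affine space over $\mathbb F_p$ to an $\mathbb F_p$-vector space is *polynomial of degree at most $s$* if all its $(s+1)$-fold differences vanish. On finite-dimensional subspaces this means that it is given by a polynomial of degree at most $s$ in the coordinates. Degrees add under bilinear products. The sum of such a map over an affine subspace of finite dimension greater than $s$ is zero.

**Definition 3.1.** A *Hecke system* is a finite-dimensional $F$-vector space $M$ with commuting endomorphisms $T_{\mathfrak p}$, given for $\mathfrak p$ outside a finite set $S$ which we are free to enlarge. We extend $T$ multiplicatively to ideals, and let it act diagonally on tensor products. For even $m$, the twist $M(m)$ has the operators $\mathfrak p^{[m]}T_{\mathfrak p}$. We call $M$ *effective* if

1. for some $\mathfrak n$, the map $a\mapsto T_{(a)}$ is polynomial on $1+\mathfrak n$ and has values in a finitely generated $A$-module;
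2. $\|T_{\mathfrak a}\|=O(|\mathfrak a|^c)$ on $M\otimes F_\infty$ for some $c$.

We call $M$ *algebraic* if $M(m)$ is effective for one, hence for all large, even $m$.

Subsystems, direct sums and tensor products of algebraic systems are algebraic. The system $W_n$ is algebraic, since $T_{(a)}=a^{-n}$ for $a\in1+\mathfrak n$.

**Proposition 3.2.** *The Hecke system $C_{k,l}(\mathcal K)$ is algebraic.*

*Proof.* The growth condition is (2). We may assume that $\mathcal K$ is a principal congruence subgroup. Enlarge $S$ so that $G(F)\backslash G(\mathbb A)/\mathcal K$ has representatives $g$ that are trivial outside $S$. Choose $\mathfrak n$ with set of prime divisors $S$ and with $\mathcal K(\mathfrak n)\subset g\mathcal Kg^{-1}$ for these $g$.

*Test functions.* Let $Y=F_\infty^{r-1}$ and $I=\mathfrak n^{\oplus(r-1)}$. Write $Y=I\oplus Y_0$ with $Y_0$ a compact open subgroup, and put
$$u(x)=\begin{pmatrix}1_{r-1}&x\\0&1\end{pmatrix},\qquad\delta_a=\operatorname{diag}(1,\dots,1,a).$$
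Given a compact open subset $B$ of the upper unipotent subgroup of $\mathrm{GL}_{r-1}(F_\infty)$, regard $\mu_c$ from (1) as the distribution $D\mapsto\mu_c(u(D)B)$ on $Y$.

A *test function* is a locally constant $\varphi\colon Y\to V_{k,l}^*$ with $\varphi(x+b)=u(b)\varphi(x)$ for $b\in I$. Its restriction to $Y_0$ is an arbitrary function on a finite quotient of $Y_0$, so $\varphi$ is polynomial on $Y$. For a $u(I)$-invariant cochain $c$ put $\langle c,\varphi\rangle=\int_{Y_0}\varphi\,d\mu_c$. Here $Y_0$ may be replaced by any compact open fundamental domain for $I$.

Finitely many functionals $c\mapsto\langle c_g,\varphi\rangle$, for various $(g,B,\varphi)$, span the dual of $C_{k,l}(\mathcal K)$. Let $s$ bound the degrees of these $\varphi$. Let $\mathfrak n'$ be the product of $\mathfrak n$ with all primes of norm at most $p^{s+k}$. We claim that
$$\langle(T_{(a)}c)_g,\varphi\rangle=\int_{Y_0}\delta_a\varphi(ax)\,d\mu_{c_g}(x)\qquad(a\in1+\mathfrak n').\tag{4}$$

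*Proof of (4).* Take the representatives for $T_{(a)}$ in block form $y=\begin{pmatrix}\alpha&\beta\\0&\delta\end{pmatrix}$. Here $\alpha$ runs modulo $\mathrm{GL}_{r-1}(\hat A^S)$, we have $(\delta\det\alpha)=(a)$, and $\beta$ runs modulo $\delta$. Let $c_\alpha$ be the part of $(T_{(a)}c)_g$ belonging to $\alpha$.

Let $I_\alpha\supset I$ be the lattice in $F^{r-1}$ that agrees with $I$ at $S$ and with $\alpha^{-1}(\hat A^S)^{r-1}$ elsewhere. For $x\in I_\alpha$, right multiplication by $u(x)$ permutes the classes $\beta$. So $c_\alpha$ is $u(I_\alpha)$-invariant. Writing $I_\alpha=I\oplus W$, we see that $\langle c_\alpha,\varphi\rangle$ is the integral of
$$\sum_{w\in W}u(-w)\varphi(x+w)$$
over a fundamental domain for $I_\alpha$. The summand is polynomial in $w$ of degree at most $s+k$. If $(\det\alpha)\ne A$, then $\#W=|(\det\alpha)|>p^{s+k}$, and the sum vanishes.

For $\alpha=1$ we may use the matrices $\gamma_b=\delta_au(b)$ with $b\in I/aI$. Their components at $S$ lie in $\mathcal K(\mathfrak n)$, so $c_\alpha=\sum_b\gamma_b^{-1}c_g$. A change of variables gives
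$$\langle\gamma_b^{-1}c_g,\varphi\rangle=\int_{(Y_0+b)/a}\delta_a\varphi(ax)\,d\mu_{c_g}(x).$$
The sets $(Y_0+b)/a$ partition a fundamental domain for $I$, and $x\mapsto\delta_a\varphi(ax)$ is a test function. This proves (4).

*Conclusion.* For large $m$, the operator $a^m\delta_a$ acts on monomials by nonnegative powers of $a$. So $a^m$ times the right side of (4) is polynomial in $a$. Its values lie in a fixed fractional ideal, because $\varphi$ and $\mu_{c_g}$ have values in finitely generated $A$-modules. ∎

## 4. Periods of algebraic Hecke systems

Let $M$ be algebraic. An even $n\ge0$ is *admissible* if $\mathfrak a^{[-n]}T_{\mathfrak a}\to0$. For such $n$ put
$$\mathcal L_n(M)=\zeta(n)^{-1}\prod_{\mathfrak p\notin S}(1-\mathfrak p^{[-n]}T_{\mathfrak p})^{-1}\in\mathrm{GL}(M\otimes F_\infty).$$
By Lemma 4.2 below, almost all $T_{\mathfrak p}$ are invertible. For large $S$, the Zariski closure of the monoid $\{T_{\mathfrak a}\}$ in $\mathrm{GL}(M)$ is therefore a group $H(M)$ independent of $S$.

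**Theorem 4.1.** *Let $M$ and $M'$ be algebraic.*

*(a) The $F$-structure $M^\sharp=\mathcal L_n(M)M$ of $M\otimes\mathbb C_\infty$ is independent of $n$ and $S$, and $(M\otimes M')^\sharp=M^\sharp\otimes M'^\sharp$.*

*(b) The $\mathbb C_\infty$-points of the Zariski closure of $\mathcal L_n(M)$ over $F$ form the coset $H(M)(\mathbb C_\infty)\,\mathcal L_n(M)$.*

Enlarging $S$ multiplies $\mathcal L_n(M)$ on the right by an $F$-automorphism of $M$, so we may do so freely. Note that $M\mapsto M^\sharp$ is functorial.

### 4.1. Ray class groups

**Lemma 4.2.** *Let $M$ be effective. There are a nonconstant $\nu\in\mathfrak n$ and a finite commutative $A$-algebra $R\subset\operatorname{End}M$ containing all $T_{\mathfrak a}$ with $\mathfrak a$ prime to $\nu$, such that $T$ induces a homomorphism $\mathrm{Cl}_{\nu^j}\to(R/\theta^jR)^\times$ for every $j\ge1$.*

*Proof.* Let $R_0$ be the $A$-span of the $T_{(a)}$ with $a\in1+\mathfrak n$, and let $s$ be the degree of $a\mapsto T_{(a)}$. Put $D'=\prod_{i=0}^sA^{\otimes i}$, with tensor products over $\mathbb F_p$. Let $D\subset D'$ be the subring spanned over $\mathbb F_p$ by the elements $\underline a=(a^{\otimes i})_i$ with $a\in1+\mathfrak n$. A product of at most $s$ linear forms in $a$ is linear in $\underline a$. Hence $\underline a\mapsto T_{(a)}$ defines a ring homomorphism $D\to R_0$.

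We show by the valuative criterion that $D'$ is integral over $D$. A homomorphism from $D'$ to a valued field is given by homomorphisms $\sigma_1,\dots,\sigma_i$ on $A$. Each $\sigma_j$ either maps $A$ into the valuation ring, or induces the place $\infty$ and gives every nonconstant element negative valuation. Choose a nonconstant $a\in1+\mathfrak n$ that is a unit for all $\sigma_j$ of the first kind. If the second kind occurs, then $\underline a$ has negative valuation, as required.

So $D'$ is finite over $D$, and $D$ is noetherian by the Artin–Tate lemma. The kernel $J$ of $D\to R_0/\theta R_0$ has finite index. By Artin–Rees there is a $c$ with $D\cap J^{j+c}D'\subset J^j$ for all $j$. As $D'/J^{1+c}D'$ is finite, there is a nonconstant $\nu\in\mathfrak n$ which, placed in any tensor slot, lies in $J^{1+c}D'$. For $a\equiv1\bmod\nu^j$ we get $\underline a-1\in J^j$. Thus
$$T_{(a)}\equiv1\bmod\theta^jR_0 .$$
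In particular $T_{(a)}$ is invertible on $M$, and hence so is every $T_{\mathfrak a}$ with $\mathfrak a$ prime to $\nu$. The algebra $R$ generated by these operators and $R_0$ lies in $\sum T_{\mathfrak b}^{-1}R_0$, where $\mathfrak b$ runs over integral representatives of $\mathrm{Cl}_\nu$. So $R$ is finite, and the congruence gives the homomorphisms. ∎

The lemma remains true for any multiple of $\nu$. We take for $S$ the set of prime divisors of $\nu$. For even $n>0$ and $C\in\mathrm{Cl}_{\nu^j}$, put $Z_n(C)=\zeta(n)^{-1}\sum_{\mathfrak a\in C}\mathfrak a^{[-n]}$, the sum being over integral ideals.

**Lemma 4.3.** *(a) The $Z_n(C)$ lie in $F^{\rm sep}$. There is a surjective homomorphism $\rho\colon\operatorname{Gal}(F^{\rm sep}/F)\to\varprojlim\mathrm{Cl}_{\nu^j}$, independent of $n$, with $\sigma Z_n(C)=Z_n(\rho(\sigma)C)$.*

*(b) For each $n$ there is a nonzero $b\in A$ such that $b^jZ_n(C)$ is integral over $A$ for all $j\ge1$ and $C\in\mathrm{Cl}_{\nu^j}$.*

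*Proof.* (a) We have $Z_n=E_{n,\phi}/w_n$, where $\phi$ is the characteristic function of $1+\nu^j\hat A$. So $Z_n$ is a regular function on the rank one scheme $\mathcal M_{\nu^j}$. The Galois action on the points of this scheme is transitive and commutes with translations. It is therefore given by a surjection onto $\mathrm{Cl}_{\nu^j}$, compatibly in $j$.

(b) By Hayes [Hay], there is $\xi\in\mathbb C_\infty^\times$ such that the Drinfeld module $\varphi$ with lattice $\xi A$ has coefficients integral over $A$, and roots of unity as leading coefficients. Fix integral representatives $\mathfrak b$ of the ideal classes, prime to $\nu$, and a nonzero $\beta\in\nu\prod\mathfrak b$. For suitable $\mathfrak b$ and $a_0$,
$$\zeta(n)Z_n(C)=\mathfrak b^{[n]}\sum_{a\in a_0+\nu^j\mathfrak b}a^{-n}.$$
Split the sum into classes modulo $\beta^j$. Each contributes $\xi^n\beta^{-jn}G_n(1/\lambda)$, where $G_n\in\bar F[Z]$ is the Goss polynomial of $\xi A$ and $\lambda\ne0$ is a $\beta^j$-torsion point of $\varphi$.

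Some $\varphi_{\beta^i}(\lambda)$ is a nonzero $\beta$-torsion point. In the integral closure of $A$ it is divisible by $\lambda$ and divides $\beta$. So $\beta/\lambda$ is integral. Finally, $\xi^n/\zeta(n)$ is algebraic, by this computation and (a), since some $Z_n(C)$ is nonzero. The bound follows. ∎

### 4.2. A deformation of the Euler product

Let $t$ be an indeterminate, acting on $A$-modules as $\theta$. We write $\boxtimes$ for tensor products over $\mathbb F_q[t]$. The Galois group acts on $F^{\rm sep}((t))$ through the coefficients.

Let $\mathcal E\subset F^{\rm sep}((t))$ consist of the series $y$ that are quotients of entire functions on $\mathbb C_\infty$, and for which $b'y(bt)$ has coefficients integral over $A$ for some nonzero $b,b'\in A$. This is a field. Let $\mathcal O\subset\mathcal E$ be the subring of functions regular at $t=\theta$. For an $F$-vector space $N$ define
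$$\operatorname{ev}\colon N\boxtimes\mathcal O\to N\otimes_F\mathbb C_\infty,\qquad v\boxtimes y\mapsto v\otimes y(\theta).$$

**Lemma 4.4.** *We have $\mathcal E\cap F((t))=F(t)$. Hence $\operatorname{ev}$ maps Galois-invariant elements of $N\boxtimes\mathcal O$ into $N$.*

*Proof.* This is É. Borel's argument. We may assume $y=\sum y_jt^j\in A[[t]]$, with $|y_j|=O(c^j)$ for some $c>1$. As $y$ is meromorphic, there is a polynomial $Q$ with $Q(0)=1$, say of degree at most $e$ with $e\ge1$, such that $Qy$ has coefficients $O(c^{-2j})$. Column operations show that the Hankel determinant $\det(y_{j+a+b})_{0\le a,b<2e}$ is $O(c^{ej}c^{-2ej})$. It lies in $A$, so it vanishes for large $j$. By [Ko, Chapter V, §5], this implies that $y$ is rational. ∎

Let $M$ be effective and $n>0$ admissible. Choose an $\mathbb F_q[t]$-basis $(e_i)$ of $R$ and put
$$\Psi_n=\zeta(n)^{-1}\sum_{\mathfrak a\text{ prime to }\nu}T_{\mathfrak a}\boxtimes\mathfrak a^{[-n]}=\sum_ie_i\boxtimes\psi_i\ \in R\boxtimes\mathbb C_\infty[[t]].$$

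**Lemma 4.5.** *(a) The $\psi_i$ are entire and lie in $\mathcal E$.*

*(b) $\Psi_n$ has a holomorphic inverse on the disc $|t|\le|\theta|$, and $\operatorname{ev}\Psi_n=\mathcal L_n(M)$.*

*(c) We have $\sigma\Psi_n=\chi(\sigma)\Psi_n$, where $\chi(\sigma)=T_{\rho(\sigma)}^{-1}\in(R\boxtimes\mathbb F_q[[t]])^\times$. The image of $\chi$ is the $t$-adic closure of $\{T_{\mathfrak a}\}$.*

*Proof.* The place $\infty$ is the only pole of $\theta$. So the norm of $\sum a_i(\theta)e_i\in R$ is comparable to $\max|a_i(\theta)|$, which is its sup norm on $|t|\le|\theta|$. By admissibility, $\Psi_n$ and its Möbius inverse converge on this disc. This gives (b).

Modulo $t^j$ we have $\Psi_n\equiv\sum_{C\in\mathrm{Cl}_{\nu^j}}T_C\boxtimes Z_n(C)$. So Lemma 4.3 gives (c) and the integrality condition in (a).

For entireness we follow Goss [Go, §8.8]. The terms with $|\mathfrak a|=q^d$ have degree $O(d)$ in $t$. Consider those in one class of $\mathrm{Cl}_\nu$, and multiply their sum by $T_{\mathfrak b}$, with $\mathfrak b$ integral in the inverse class. This does not change the maximum absolute value of the coefficients. Up to a constant we obtain $\sum T_{(a)}\boxtimes a^{-n}$, summed over $a\in\mathfrak b\cap(1+\nu A)$ with $|a|=q^d|\mathfrak b|$.

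This set is a union of cosets of $W=\{w\in\nu\mathfrak b:|w|\le q^{d/2}\}$, and $\dim_{\mathbb F_p}W\ge d/2-O(1)$ by Riemann–Roch. Expand $(a+w)^{-n}$ in powers of $w/a$. The map $w\mapsto T_{(a+w)}\boxtimes w^j$ is polynomial of degree at most $s+j$, so only $j\ge\dim W-s$ contributes. The coefficients are therefore at most $q^{-d^2/4+O(d)}$, and the $\psi_i$ are entire. ∎

### 4.3. Proof of Theorem 4.1

Write $y^{(j)}$ for the series obtained from $y$ by raising its coefficients to the power $q^j$. We use the following case of [Ch, Theorem 1.2].

*Let $\Xi$ be a square matrix over $\bar F[t]$ whose determinant is nonzero at $0$ and at all $\theta^{1/q^j}$, $j\ge1$. Let $\psi$ be a column of entire functions with $\psi^{(-1)}=\Xi\psi$. Then every $\bar F$-linear relation among the entries of $\psi(\theta)$ is the value at $\theta$ of an $\bar F[t]$-linear relation among the entries of $\psi$.*

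In Steps 1–3 the systems are effective, $n>0$, and $\nu$ is chosen to work for all systems involved.

*Step 1: part (a).* By Lemma 4.5(c), the elements $\Psi_n^{-1}\Psi_{n'}$ and $\Psi_n(M\otimes M')^{-1}\bigl(\Psi_n(M)\otimes\Psi_n(M')\bigr)$ are Galois-invariant. By Lemma 4.4, their evaluations are $F$-automorphisms.

*Step 2: the closure lies in the coset.* Put $\mathcal L=\mathcal L_n(M)$, $H=H(M)$ and $\mathbb T=R\otimes_AF$. Regard $\mathbb T^\times$ as a commutative algebraic group over $F$. It contains $H$, and $\Psi_n$ is a point of it with values in $F\boxtimes\mathcal O$.

Let $P$ be an $H$-invariant regular function on $\mathbb T^\times$, defined over $F$. By Lemma 4.5(c) and continuity, $P(\Psi_n)$ is Galois-invariant. Hence $P(\mathcal L)\in F$. Such functions separate the cosets of $H$, because $\mathbb T^\times/H$ is affine. So $H\mathcal L$ is cut out by equations over $F$.

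*Step 3: the closure contains the coset.* By Step 1 we may assume $n=qn'$ with $n'$ admissible. Then $\Psi_n^{(-1)}=\Psi_{n'}$. By Lemmas 4.4 and 4.5, the column $\psi=(\psi_i)$ satisfies $\psi^{(-1)}=\Upsilon\psi$, where $\Upsilon$ is a matrix over $F(t)$ that is holomorphic and invertible on $|t|\le|\theta|$. The column $\psi'$ of all monomials in the $\psi_i$ up to a given degree satisfies an equation of the same kind, with a matrix $\Upsilon'$.

Let $d\in F[t]$ be the least common denominator of $\Upsilon'$, with $d(0)=1$. The function $\eta=\prod_{j\ge1}d^{(j)}$ is entire, $\eta^{(-1)}=d\eta$, and $\eta(\theta)\ne0$. So Chang's theorem applies to $\eta\psi'$ and $\Xi=d\Upsilon'$.

Now let $P$ be a polynomial function on $\mathbb T$, defined over $F$, with $P(\mathcal L)=0$. Put $P_0(Z)=P(\sum Z_ie_i)$, so that $P_0(\psi(\theta))=0$. We obtain a finite extension $E/F$ and $P_1\in E[t,Z]$ with $P_1(t,\psi)=0$ and $P_1(\theta,Z)=P_0(Z)$. The norm $P_2=N_{E/F}P_1\in F[t,Z]$ satisfies
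$$P_2(t,\psi)=0,\qquad P_2(\theta,Z)=P_0(Z)^{[E:F]}.$$
Apply a $\sigma$ with $\chi(\sigma)=T_{\mathfrak a}$. It follows that $P_2$ vanishes on the coordinates of $T_{\mathfrak a}\Psi_n$. Setting $t=\theta$ gives $P(T_{\mathfrak a}\mathcal L)=0$. Hence $P$ vanishes on $H\mathcal L$.

*Step 4: general systems.* Choose an even $m>0$ with $M(m)$ effective. By (3),
$$\mathcal L_n(M)\in F^\times\zeta(m)\,\mathcal L_{n+m}(M(m))$$
for every admissible $n\ge0$. Together with (3), this reduces (a) to Step 1.

For (b) we may then take $n>0$. Since $\mathcal L_{n+m}(F(m))\in F^\times\zeta(m)^{-1}$, the homomorphism $(x,y)\mapsto x/y$ sends $\mathcal L_{n+m}(M(m)\oplus F(m))$ into $F^\times\mathcal L_n(M)$. It maps $H(M(m)\oplus F(m))$ onto $H(M)$. So (b) follows from the effective case. ∎

## 5. The field of definition of the residue map

### 5.1. The main results

Let $C$ be a finite direct sum of spaces $C_{k,l}(\mathcal K)$, where $r,k,l,\mathcal K$ may vary. Let $\mathcal S$ be the sum of the corresponding spaces $S_{k,l}(\mathcal K,F)$.

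**Theorem 5.1.** *We have $\operatorname{Res}(\mathcal S)=C^\sharp$. The $\mathbb C_\infty$-points of the Zariski closure over $F$ of $\operatorname{Res}$ in $\operatorname{Isom}(\mathcal S,C)$ form the set $H(C)(\mathbb C_\infty)\circ\operatorname{Res}$.*

*Proof.* The rational rank one forms of weight $n$ and level $\mathfrak n$ are the elements of $W_n^\sharp$. For $n>0$ this is Remark 2.2. For other $n$, multiply by $w_m$ with $m$ large, and use that $W_{n+m}^\sharp=W_n^\sharp w_m$ by Theorem 4.1(a).

For the first claim it suffices to treat one summand, with $\mathcal K=\mathcal K(\mathfrak n)$. The case $l=0$ is Proposition 2.1. In general, multiplication by $w(\det g)$ commutes with $\operatorname{Res}$ and defines a morphism of Hecke systems $W_n\otimes C_{k,l}\to C_{k,l-n}$. By Theorem 4.1(a),
$$W_n^\sharp\cdot C_{k,l}^\sharp\subset C_{k,l-n}^\sharp .$$
If $\operatorname{Res}f\in C_{k,l}^\sharp$, it follows that $wf$ is rational for all $w\in W_l^\sharp$, of any level. So $f$ is rational. Conversely, let $f$ be rational and choose $0\ne w\in W_l^\sharp$. Then $w^{-1}\in W_{-l}^\sharp$, and $\operatorname{Res}f=w^{-1}\operatorname{Res}(wf)\in C_{k,l}^\sharp$.

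Thus $\operatorname{Res}=\mathcal L_n(C)\circ\iota$ for an $F$-isomorphism $\iota\colon\mathcal S\to C$. The second claim is now Theorem 4.1(b). ∎

By (2) and the centrality of the $T_{\mathfrak p}$, this proves parts (a) and (b) of the theorem in the Introduction.

**Corollary 5.2.** *An $F$-subspace $C'\subset C$ is stable under almost all $T_{\mathfrak p}$ if and only if $\operatorname{Res}^{-1}(C'\otimes\mathbb C_\infty)$ is spanned by rational forms. An $F$-linear map between two cochain spaces commutes with almost all $T_{\mathfrak p}$ if and only if the induced map on cusp forms preserves rationality.*

*Proof.* If $C'$ is stable, then $C'^\sharp\subset C^\sharp$ spans $C'\otimes\mathbb C_\infty$. Conversely, suppose that $\operatorname{Res}$ maps $\mathcal S'\otimes\mathbb C_\infty$ onto $C'\otimes\mathbb C_\infty$ for a subspace $\mathcal S'\subset\mathcal S$. This is a closed condition over $F$, so it holds on all of $H(C)\circ\operatorname{Res}$. Hence $H(C)$ preserves $C'$. For maps, apply this to the graph. ∎

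In particular, the filtrations and hyperderivative maps of [BGP] are defined over $F$, for every $A$ and every level.

**Corollary 5.3.** *The $F[G(\mathbb A)]$-modules $\varinjlim S_{k,l}(\mathcal K,F)$ and $\varinjlim C_{k,l}(\mathcal K)$ are isomorphic.*

*Proof.* Fix $n$ as in the Introduction. For large $S$, the $F$-algebra $\mathbb T_{\mathcal K}$ generated by the $T_{\mathfrak p}$ with $\mathfrak p\notin S$ is independent of $S$, and so is the coset $\mathcal L\,\mathbb T_{\mathcal K}^\times$. The restriction maps between these artinian algebras are surjective, hence surjective on the cosets.

Choose compatible elements of the cosets along a cofinal sequence of levels. At each level the resulting operator is a polynomial in the $T_{\mathfrak p}$ with $\mathfrak p$ outside any prescribed finite set, so it commutes with $G(\mathbb A)$. Compose its inverse with $\operatorname{Res}$. ∎

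### 5.2. Examples

Let $r=2$, $A=\mathbb F_q[\theta]$ and $\mathcal K=G(\hat A)$. Let $\tilde\pi$ be the Carlitz period, and take $u,g,h,\Delta$ as in [Ge]. Our $T_{\mathfrak p}$ is $\mathfrak p^{l-k}$ times the operator used there, where $\mathfrak p$ also denotes the monic generator. We write $a_{\mathfrak p}$ for the eigenvalues of the latter operator.

The coefficient form $\tilde\pi^{q-1}g$ is rational, and $\zeta(q-1)\in F^\times\tilde\pi^{q-1}$. The form $\tilde\pi h$ is up to sign a Poincaré series of type $1$, and it has $a_{\mathfrak p}=\mathfrak p$. So $\tilde\pi^qh$ is rational by Theorem 5.1. Since $g$ and $h$ generate all forms, $S_{k,l}(\mathcal K,F)$ consists of the forms $\tilde\pi^{k-l}f$ with $f\in F[[u]]$.

**Corollary 5.4.** *Let $f\in S_{k,l}(\mathrm{GL}_2(A))$ be an eigenform with $u$-expansion over a finite extension $E/F$. For every integer $s>k/2$ with $s\equiv l\bmod(q-1)$, the cochain $\operatorname{Res}f$ takes its values in*
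$$\tilde\pi^{-s}\prod_{\mathfrak p}(1-a_{\mathfrak p}\mathfrak p^{-s})^{-1}\cdot(V_{k,l}\otimes_FE).$$

*Proof.* As $k\equiv2l \bmod (q-1)$, we may represent the type by $k-s$. Apply Theorem 5.1 with $n=0$. ∎

Finally let $q=3$ and $f=h^2g=u^2-(\theta^3-\theta)u^4+\cdots$. This is the special eigenform of weight $10$ in [BGP, Table 1]. For monic $a$, the coefficient of $u^2$ in its $a$-th Hecke transform is $a$ times an $\mathbb F_3$-linear function of $a$ (see [Ge, §7] and [Ar]). That function is also multiplicative, so it is a ring homomorphism. Its value at $\theta$ gives
$$a_{\mathfrak p}=\mathfrak p(\theta)\,\mathfrak p(-\theta^3-\theta).$$
A multiplicative relation between the two factors would force $\mathfrak p(-\theta^3-\theta)=\pm\mathfrak p(\theta)^3$, which differentiation rules out. So the pair $(\Delta,f)$, each taken with $l=k$, has $H=\mathbb G_m^2$. The residues of $\Delta$ lie in $\tilde\pi^{-2}F$. Hence every nonzero residue of $h^2g$ is algebraically independent of $\tilde\pi$ over $F$.

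## A. Appendix

We prove Proposition 1.1.

### A.1. Construction of the residue

Quotients of polynomials by products of $F_\infty$-linear forms are dense among the holomorphic functions of a given degree, by the definition of the standard affinoid covering. By partial fractions they are spanned by the $\ell^{-\mathbf m}$. This gives uniqueness.

Let $\sigma$ be an oriented chamber in the apartment of a basis $x$. The preimage of its interior is a polyannulus in the coordinates $x_i/x_r$. Define $\operatorname{res}(f)(\sigma)$ as $[x](\sigma)$ times the constant term of $f\,dz/\bigwedge d\log x_i$, where $dz=\bigwedge dz_i$. It suffices to check the values on $\ell^{-\mathbf m}$, since harmonicity then follows by density.

On the polyannulus each $\ell_i$ has a unique dominant term:
$$\ell_i=c_ix_{j(i)}\Bigl(1+\sum_{j\ne j(i)}c_{ij}\,x_j/x_{j(i)}\Bigr).$$
Consider $\eta=\det(\ell)\,\ell^{-\mathbf m}dz=\ell^{\mathbf 1-\mathbf m}\bigwedge d\log\ell_i$. Its constant term is $\prod c_i^{1-m_i}$ times a universal power series in the $c_{ij}$ over $\mathbb Z$. We may compute this series over $\mathbb Q$, where exact forms have constant term zero.

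If $\mathbf m\ne\mathbf 1$, then $\eta$ is exact. If $\mathbf m=\mathbf 1$, it differs from $\bigwedge d\log x_{j(i)}$ by an exact form. The map $i\mapsto j(i)$ is a permutation exactly when $\sigma$ lies in the apartment of $\ell$, and its sign then compares the two orientations. This proves (a).

### A.2. Spanning by apartments

Finite subgroups of $\Gamma$ embed in a pro-$p$ group, so they are $p$-groups and are conjugate into $U(F)$. The stabilizer $\Gamma_\sigma$ of a simplex is finite and fixes it pointwise. Call $\sigma$ *stable* if $\Gamma_\sigma=1$.

*Supports.* Let $N$ be a finite-dimensional representation of $\Gamma$ in characteristic $p$, and let $c\in C_{\rm har}(N)^\Gamma$. Conjugate $\Gamma_\sigma$ into $U(F)$, and restrict $\mu_c$ to an open and closed fundamental domain for it. This shows that $c=\sum_{\gamma\in\Gamma_\sigma}\gamma c'$ for some cochain $c'$. Hence
$$c(\sigma)\in\Bigl(\sum_{\gamma\in\Gamma_\sigma}\gamma\Bigr)N.\tag{5}$$
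The norm element spans the socle of the group algebra of a $p$-group, so $c(\sigma)\ne0$ implies $\#\Gamma_\sigma\le\dim N$. Since $\Gamma$ has finite covolume [Har], only finitely many orbits satisfy this. The first claim of (b) follows.

*Stable chambers determine $c$.* Let $0\neq c\in C_{\rm har}(V_{k,l})^\Gamma$ and $\mathfrak p\mid\mathfrak n$. The group $\Gamma$ preserves an $A_{(\mathfrak p)}$-lattice in $V_{k,l}$ and acts trivially on its reduction. Scale $c$ so that it has values in this lattice and nonzero reduction. By (5), the reduction vanishes on unstable chambers. So $c$ is nonzero on a stable one.

*The unstable complex.* Let $X^u$ be the subcomplex of unstable simplices, and $\mathcal T$ the poset of nonzero proper subspaces of $F^r$. They are homotopy equivalent by [BC], which adapts an argument of Quillen and Grayson. We give a version that keeps track of apartments. We use [Qu, 1.7–1.8]: if a downward closed subset of a product of two posets has contractible fibres in both directions, then both projections are homotopy equivalences.

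For $W\in\mathcal T$ let $\Gamma_W$ be its pointwise stabilizer, and let $X_W$ be the union of the fixed sets of the nontrivial elements of $\Gamma_W$. Fixed sets of finite groups are nonempty and convex. So by Quillen's lemma, $X_W$ is equivalent to the poset of nontrivial finite subgroups of $\Gamma_W$. Its inclusion into the poset of nontrivial locally finite subgroups is an equivalence, since the fibres are directed. The latter poset contracts by $P\le PQ\ge Q$, where $Q\ne1$ is the normal elementary abelian subgroup of $\Gamma_W$ acting trivially on $F^r/W$. Thus $X_W$ is contractible.

For unstable $\sigma$, the poset $\{W:\sigma\subset X_W\}$ contracts by $W\le W+W'\ge W'$, where $W'\neq0$ is the fixed space of $\Gamma_\sigma$. Apply Quillen's lemma to $\{(\sigma,W):\sigma\subset X_W\}$. By the carrier lemma, a homotopy equivalence $|\mathcal T|\to X^u$ is given by any map that sends each simplex $W_0<\dots<W_j$ into $X_{W_0}$. Such maps exist and are unique up to homotopy, also on subcomplexes.

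Let $\ell\in G(F)$. The subspaces $W_J=\langle\ell_i:i\in J\rangle$ form a sphere in $\mathcal T$. Map $W_J$ to the point of the apartment of $\ell$ with coordinates $-\tau$ on $J$ and $0$ elsewhere, and extend affinely. Each point of the sphere has barycentric coordinate at least $1/r$ at some $W_J$. For all large $\tau$ its image is fixed by a transvection $\ell_{i'}\mapsto\ell_{i'}+b\ell_i$ in $\Gamma_{W_J}$, where $i\in J$, $i'\notin J$ and $b\ne0$ is fixed. So this map is of the kind just described.

It follows that the stable part $[\ell]^{\rm st}$ of $[\ell]$ is a finite chain, whose boundary represents the class of this sphere up to sign. By the Solomon–Tits theorem, $H_*(X,X^u)$ is concentrated in degree $r-1$ and generated by the $[\ell]^{\rm st}$.

*Conclusion.* The bounded complex $C_*(X,X^u)$ consists of free $\mathbb Z[\Gamma]$-modules and is exact below its top degree, so it splits. Hence the top cycles of $C_*(X,X^u)\otimes_\Gamma V_{k,l}$ are spanned by the $[\ell]^{\rm st}\otimes v$.

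For $c\in C_{\rm har}(V_{k,l})^\Gamma$ put $\iota(c)=\sum\sigma\otimes c(\sigma)$, summed over stable chambers modulo $\Gamma$. This is a cycle, because every chamber containing a stable face is stable. We showed that $\iota$ is injective, and it sends $\sum_\gamma\gamma([\ell]\otimes v)$ to $[\ell]^{\rm st}\otimes v$. This proves (b).

### A.3. Boundedness and injectivity

*Boundedness.* Let $\Lambda$ be the lattice attached to $(z,g)$, and scale $z$ so that its shortest vector has length $1$. Let $x$ run through shortest representatives of the nonzero classes of $\theta^{-1}\Lambda/\Lambda$. The $\theta$-torsion points satisfy
$$|e_\Lambda(x)|=|x|\prod_{\lambda\in\Lambda,\ 0<|\lambda|<|x|}|x/\lambda|\ \ge|\theta|^{-1}.$$
So the coefficients of $\varphi_\theta$ are bounded. The coefficients of positive weight have no common zero on the projective Satake compactification [BBP, §§9–10]. Hence every modular form is bounded in this normalization.

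The top coefficient $\Delta=\pm\theta\prod_x e_\Lambda(x)^{-1}$ has no zeros on $\tilde\Omega$, and it has finite order at each of the finitely many cusps. So $f^N/\Delta$ is a modular form for large $N$, and $|f|^N=O(|\Delta|)$.

Let $\varrho=\max|x|$. The $x$ span $F\Lambda$, so $\operatorname{vol}(z)=O(\varrho^r)$ by Hadamard's inequality. The displayed product shows that $|\Delta|$ decays faster than any power of $\varrho$. Thus $|f|\operatorname{vol}^{k/r}$ is bounded.

*Injectivity.* Let $f\ne0$. For a vertex $v$, let $\phi(v)$ be the supremum of $|f|\operatorname{vol}^{k/r}$ over its preimage. Choose $v$ with $\phi(v)>|\pi|^{1/r}\sup\phi$. After changing coordinates and scaling, $v$ is the standard vertex and $\phi(v)=1$.

The reduction $f_0$ of $f$ at $v$ is a nonzero rational function of degree $-k$, with poles only on hyperplanes rational over the residue field of $F_\infty$. Let $x$ be an orthonormal basis for $v$, and consider the chamber $|\pi x_r|<|x_1|<\dots<|x_r|$. The Laurent series of $f$ there has integral coefficients, and it reduces to the iterated Laurent expansion of $f_0$, taken first in $\bar x_1$, then in $\bar x_2$, and so on. At each vertex of the chamber, every term is bounded by the sup norm of $f$. These statements are clear for quotients by products of linear forms, and they follow in general by density.

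We construct inductively coordinates $\bar x_j$, integers $m_j\ge1$ and nonzero functions $f_j=(\bar x_j^{m_j}f_{j-1})|_{\bar x_j=0}$. Suppose that this is done up to $j<r$. Complete the coordinates to a basis and lift it. The Laurent series of $f$ has a term with unit coefficient and first exponents $-m_1,\dots,-m_j$. At the vertex $v_j$ where $|x_i|=|\pi|$ for $i\le j$ and $|x_i|=1$ otherwise, we get
$$|\pi|^{jk/r-(m_1+\dots+m_j)}\le\phi(v_j)<|\pi|^{-1/r}.$$
Hence $m_1+\dots+m_j\le jk/r<k$, and $f_j$ has negative degree. It therefore has a pole, of some order $m_{j+1}\ge1$, along a rational hyperplane $\bar x_{j+1}=0$.

At the end, $x^{-\mathbf m}$ occurs in the Laurent series of $f$ with all $m_i\ge1$. So $\operatorname{res}(x^{\mathbf m-\mathbf 1}f)\ne0$. Since $x^{\mathbf m-\mathbf 1}\in F[z]_{k-r}\otimes F_\infty$, this proves (c). ∎
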